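\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Divergence of fluctuations in dimension three]{Divergence of fluctuations for first and last passage percolation on Poisson points in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the spirit of Bismut's idea of perturbing the points of a Poisson process, we prove that passage times have unbounded fluctuations in two three-dimensional growth models. For the Euclidean first-passage percolation of Howard and Newman, the passage time over distance $n$ fluctuates by at least a multiple of $(\log n)^{1/3}$. The same bound holds for the longest chain among $n$ random points of the unit cube.
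\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a Poisson process of unit intensity in $\R^d$, and fix $\alpha>1$. For $x\in\R^d$, let $q(x)$ be the point of $Q$ nearest to $x$. Euclidean first-passage percolation, introduced by Howard and Newman \cite{HN97}, is the random pseudo-metric
\begin{equation}\label{T}
T(x,y):=\inf\Big\{\sum_{i=0}^{k-1}|q_{i+1}-q_i|^\alpha:\ q_0=q(x),\ q_k=q(y),\ q_0,\dots,q_k\in Q\Big\}.
\end{equation}
The ratio $T(0,x)/|x|$ converges to a constant $\mu\in(0,\infty)$ as $|x|\to\infty$.

A basic open problem on first-passage percolation in dimension $d\geq3$ is whether the fluctuations of the passage time tend to infinity at all (cf. \cite[Chapter 3]{ADH}). The aim of this paper is to answer it for \eqref{T} when $d=3$. Our first result is the following.

\begin{theorem}\label{Main1}
Let $d=3$ and $\alpha>1$. There is a $c>0$ such that, for all large $|x|$ and every interval $I$ of length at most $c(\log|x|)^{1/3}$,
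$$
\P\big(T(0,x)\in I\big)\leq1-c.
$$
In particular, $\mathrm{Var}\,T(0,x)\geq c'(\log|x|)^{2/3}$ for some $c'>0$, and no centering makes the family $T(0,x)$ tight.
\end{theorem}

\begin{remark}
The theorem has no unproved hypothesis on curvature or concentration. The bound is far from the growth $|x|^\chi$, $\chi\approx0.24$, suggested by simulations. The proof uses rotation invariance and does not apply to lattice models. It gives nothing for $d\geq4$.
\end{remark}

Our second result concerns the three-dimensional version of Ulam's problem. A \emph{chain} in $\R^3$ is a sequence of points that increases strictly in each coordinate. Let $H_N$ be the largest size of a chain among $N$ independent uniform points of $[0,1]^3$. Bollob\'as and Winkler \cite{BW} showed that $H_N/N^{1/3}$ converges to a constant $\beta\in(0,\infty)$.

\begin{theorem}\label{Main2}
There is a $c>0$ such that, for all large $N$ and every interval $I$ of length at most $c(\log N)^{1/3}$,
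$$
\P(H_N\in I)\leq1-c.
$$
In particular, $\mathrm{Var}\,H_N\geq c'(\log N)^{2/3}$ for some $c'>0$.
\end{theorem}

In the plane much is known. Newman and Piza \cite{NP} proved that the variance of lattice passage times grows at least logarithmically, and Pemantle and Peres \cite{PP} proved non-tightness for exponential weights. Lower bounds on the fluctuations themselves, for general weights, are in \cite{Ch2,DHHX,BC}. Rotation invariant planar models are studied in \cite{BSS}, and the planar Ulam problem is solved in \cite{BDJ}. In higher dimensions there are upper bounds for both of our models \cite{HN01,BB}. There are also lower bounds for other quantities, namely the fluctuation of the whole shape \cite{Zh} and the non-random fluctuation \cite{Na}. To our knowledge, no divergent lower bound on the variance of a point-to-point passage time was known for $d\geq3$, in these models or on the lattice.

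The natural route to such a bound combines two inequalities between the fluctuation exponent $\chi$ and the wandering exponent $\xi$:
$$
2\chi\geq1-(d-1)\xi,\qquad 2\xi\leq1+\chi.
$$
The first goes back to Wehr and Aizenman \cite{WA}, and both are in \cite{NP}; see also \cite{Ch1,AD}. For $d=3$ they give only $\chi\geq0$, and this is the main difficulty. If geodesics stay within $O(\sqrt t)$ of the axis at distance $t$ from their starting point, then each dyadic scale adds a constant to the variance. So there is a logarithm to be gained, but only if nothing is lost in the wandering estimate. The usual proof of that estimate is a union bound over the places a geodesic may visit. It loses at least a logarithm, and it needs tail bounds that do not follow from a bound on the variance.

We avoid the union bound by perturbing the Poisson process, in the spirit of Bismut's approach to Poisson functionals \cite{Bi}, used by Song and Zhang \cite{SZ}. There one moves the Poisson points, accounts for the move by a Girsanov density, and concludes that a functional which responds to the move has a law that is spread out. We use two finite perturbations in place of derivatives. Suppose that the passage time is concentrated in an interval of length $\sigma$.

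The first perturbation \emph{bends} the environment by an angle $\eps$ at distance $t$ from the origin. This changes the law of the passage time by no more than a shift of order $\eps^2t$. A geodesic that passes at distance $r$ on the inner side of the bend gains a multiple of $\eps r$. Hence $r\lesssim\sqrt{\sigma t}$, with no further loss. The second perturbation adds points in tubes of this width, on about $\log n$ scales at once. Its Girsanov density is bounded in $L^2$, and it changes the passage time by about $\sqrt{(\log n)/\sigma}$. Therefore $\sigma^3\gtrsim\log n$.

The second step is of the same type as the arguments of \cite{NP,Ch2}. The idea of bounding wandering through an exact symmetry of the environment was used by Dembin, Elboim, Hadas and Peled \cite{DEHP} for harmonic minimal surfaces, where the symmetry is a shear. Our models have no such shear, and the bending constructions replace it.

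The paper is organized as follows. Section 2 describes the perturbations and proves a criterion for large fluctuations. Section 3 shows that a geodesic of \eqref{T} crosses many planes in a regular way. Sections 4 and 5 contain the proofs of Theorems \ref{Main1} and \ref{Main2}.

Convention: From now on $d=3$. The letters $C,c$ denote positive constants that depend at most on $\alpha$ and may change from line to line. We write $e_1,e_2,e_3$ for the standard basis, $B(y,R)$ for the open ball, and $|Z|$ for the volume of a set $Z$. The parameter $n$ is always large.

\section{Perturbations of a Poisson process}

\subsection{Changes of measure}
The following facts are immediate from the mapping and superposition theorems and the formula for the Laplace functional (cf. \cite{LP}).

\begin{lemma}\label{Le21}
\begin{enumerate}[(i)]
\item Let $N,F\subset\R^3$ be disjoint Borel sets, and let $\Psi$ be a rotation about some line, with $N\cap\Psi(F)=\emptyset$. If $\tilde Q$ is an independent copy of $Q$, then
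$$
(Q\cap N)\cup\Psi(Q\cap F)\cup\big(\tilde Q\setminus(N\cup\Psi(F))\big)
$$
has the law of $Q$.
\item Let $f_1,f_2,f_3$ be positive bounded functions on $[0,n]$, each with integral $n$. The map $x\mapsto(\int_0^{x_i}f_i)_{i=1,2,3}$ preserves the coordinatewise order. It sends a Poisson process on $[0,n]^3$ with intensity $f_1(x_1)f_2(x_2)f_3(x_3)$ to one with unit intensity.
\item (Girsanov) Let $f\geq0$ be bounded with bounded support. Let $Q^f$ be the union of $Q$ and an independent Poisson process of intensity $f$. The law of $Q^f$ has density $e^{-\int f}\prod_{z\in Q}(1+f(z))$ with respect to the law of $Q$. This density has second moment $e^{\int f^2}$. Hence, for every measurable set $\mathcal A$ of configurations,
\begin{equation}\label{Gir}
\P(Q^f\in\mathcal A)\leq\Big(e^{\int f^2}\,\P(Q\in\mathcal A)\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{A criterion for large fluctuations}
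\begin{proposition}\label{Pr22}
For $A\geq1$ and $\delta\in(0,1)$ there are $\eta_0,c_0>0$ with the following property.

Let $\Phi$ be a real functional of $Q$, let $\sigma\geq1$, and let $\cT\subset[1,\infty)$ have $m\geq1$ elements. Let $Z_t$, $t\in\cT$, be disjoint bounded sets with $|Z_t|\leq A\sigma t^2$. For each $t$, let $\cC_t$ be a family, depending measurably on $Q$, of $K_t$ disjoint subsets of $Z_t$, each of volume at least $\delta$. Assume that
\begin{enumerate}[(a)]
\item $K_t\leq At$ and $\E K_t\geq\delta t$ for each $t\in\cT$;
\item if a finite set $P\subset\bigcup_tZ_t$ meets $j$ members of $\bigcup_t\cC_t$, then
$$|\Phi(Q\cup P)-\Phi(Q)|\geq\delta j.$$
\end{enumerate}
If $\P(\Phi(Q)\in I)\geq1-\eta_0$ for an interval $I$ of length $\sigma$, then $\sigma\geq c_0m^{1/3}$.
\end{proposition}

\begin{proof}
Put $\theta:=(A\sigma m)^{-1/2}\leq1$ and $f:=\sum_t\theta t^{-1}1_{Z_t}$. Then $\int f^2\leq1$, so \eqref{Gir} gives
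\begin{equation}\label{Up}
\P\big(|\Phi(Q^f)-\Phi(Q)|>\sigma\big)\leq\eta_0+\sqrt{e\eta_0}.
\end{equation}
Let $S:=\sum_tK_t/t$. By (a), $S\leq Am$ and $\E S\geq\delta m$. Hence $\P(S\geq\delta m/2)\geq\delta/(2A)$.

Given $Q$, the number $j$ of members of $\bigcup_t\cC_t$ that receive a new point is a sum of independent Bernoulli variables. On $\{S\geq\delta m/2\}$ its conditional mean is at least
$$
\sum_tK_t\big(1-e^{-\delta\theta/t}\big)\geq\frac{\delta\theta S}{2}\geq\frac{\delta^2}{4}\Big(\frac{m}{A\sigma}\Big)^{1/2}=:M.
$$
Suppose that $M\geq8\sigma/\delta$. By Chebyshev's inequality, $j\geq M/2$ with conditional probability at least $1/2$. By (b), the left side of \eqref{Up} is then at least $\delta/(4A)$. This is impossible if $\eta_0$ is small in terms of $A$ and $\delta$. So $M<8\sigma/\delta$, which is the claim.
\end{proof}

\section{Regular points of geodesics}

Almost surely the infimum in \eqref{T} is attained for all $x,y$ (see \cite{HN01}). A minimizing sequence is called a geodesic. We identify it with the polygonal curve through its vertices, and we fix a measurable choice of geodesics. Write $T_\ell:=T(0,\ell e_1)$.

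We use the following consequence of the moderate deviation bound of Howard and Newman \cite[Theorem 2.2]{HN01}: for some $\kappa>0$,
\begin{equation}\label{HN}
\P\big(|T_\ell-\mu\ell|\geq\ell^{2/3}\big)\leq C\exp(-\ell^\kappa),\qquad\ell\geq1.
\end{equation}
By joining the points $q(z)$, with $z$ running along the segment $[x,y]$ in steps of length at most one, we also get
\begin{equation}\label{Lin}
\E T(x,y)\leq C(1+|x-y|).
\end{equation}

\subsection{Good cubes}
For $D\in\{1,2,4,\dots\}$, a \emph{$D$-cube} is a set $Dk+[0,D)^3$ with $k\in\Z^3$. For a $D$-cube $\Delta$, let $B_\Delta(a)$ be the ball of radius $aD$ with the same center. Let $T^\Delta$ be the passage time over paths whose vertices lie in $B_\Delta(100)$. Put $h_D:=D^{1/(20\alpha)}$. We call $\Delta$ \emph{good} if the following two conditions hold, and \emph{bad} otherwise.
\begin{enumerate}[(G1)]
\item Every ball of radius $h_D$ centered in $B_\Delta(40)$ meets $Q$, and $B_\Delta(100)$ contains at most $D^4$ points of $Q$.
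\item $\big|T^\Delta(u,v)-\mu|u-v|\big|\leq D^{3/4}$ for all $u,v\in Q\cap B_\Delta(40)$.
\end{enumerate}
This event depends only on $Q\cap B_\Delta(100)$.

\begin{lemma}\label{Le31}
After decreasing $\kappa$, there is a $D_0$ such that for $D\geq D_0$ each $D$-cube $\Delta$ is bad with probability at most $\exp(-D^\kappa)$. If $\Delta$ is good and $D\geq D_0$, then
\begin{equation}\label{Euc}
\big|T(u,v)-\mu|u-v|\big|\leq D^{3/4},\qquad u,v\in Q\cap B_\Delta(10).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{HN} and Poisson tail bounds, the following hold outside an event of probability at most $\exp(-D^\kappa)$, with a smaller $\kappa$:
\begin{itemize}
\item (G1), with $40$ replaced by $200$;
\item $|T(x,y)-\mu|x-y||\leq|x-y|^{2/3}$ for all $x,y\in\Z^3\cap B_\Delta(102)$ with $|x-y|\geq D^{1/2}$.
\end{itemize}
On this event, chaining nearest points gives $T(x,y)\leq Ch_D^\alpha(1+|x-y|)$ for all $x,y\in B_\Delta(102)$. Note that $h_D^\alpha=D^{1/20}$. We apply this bound to pairs at distance at most $2D^{1/2}$, and we round the other pairs to $\Z^3$. This proves the inequality in \eqref{Euc} for all $u,v\in Q\cap B_\Delta(101)$.

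A geodesic between points of $Q\cap B_\Delta(40)$ then costs at most $81\mu D$. Since $\alpha>1$, its edges are shorter than $D$. If it left $B_\Delta(100)$, its first vertex outside would lie in $B_\Delta(101)$, and its cost would be at least $120\mu D-2D^{3/4}$. So it stays inside, and (G2) holds.

Now let $\Delta$ be good and $u,v\in Q\cap B_\Delta(10)$. Then $T(u,v)\leq T^\Delta(u,v)\leq21\mu D$, so a geodesic from $u$ to $v$ has edges shorter than $D$. If it left $B_\Delta(39)$, its part up to the first vertex outside would cost at least $29\mu D-D^{3/4}$ by (G2). This is too much. Hence $T(u,v)=T^\Delta(u,v)$.
\end{proof}

\subsection{The cone property}
For dyadic $D\geq D_0$, we call $y\in\R^3$ \emph{$D$-regular} if, for every dyadic $D'\geq D$, the $D'$-cube containing $y$ is good. For such $y$, \eqref{Euc} gives
\begin{equation}\label{Reg}
\big|T(u,v)-\mu|u-v|\big|\leq2R^{3/4},\qquad u,v\in Q\cap B(y,9R),\quad R\geq D.
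\end{equation}
We enlarge $D_0$ when necessary.

\begin{lemma}\label{Le32}
Let $y$ be a $D$-regular point on a geodesic $\gamma$, and let $z\neq y$ be an endpoint of $\gamma$. With $C$ independent of $D$, we have:
\begin{enumerate}[(i)]
\item for $R\geq D$, every edge of $\gamma$ that comes within distance $R$ of $y$ has length at most $CR^{3/4}$;
\item every $u\in\gamma$ between $y$ and $z$ satisfies $|u-y|\leq2|z-y|+CD$ and
$$
\Big|u-y-|u-y|\frac{z-y}{|z-y|}\Big|\leq C\big(D+|u-y|^{7/8}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\ell$ be the length of such an edge. The edge is itself a geodesic, and its ends are within $R+\ell$ of $y$. So $\ell^\alpha\leq\mu\ell+2(R+\ell)^{3/4}$ by \eqref{Reg}, and this implies $\ell\leq CR^{3/4}$.

(ii) Orient $\gamma$ from $y$ to $z$. Let $y,u,u'$ appear in this order on $\gamma$, with $|u-y|,|u'-y|\leq R$ and $R\geq D$. Replace each of the three points by the initial vertex of its edge. Since $T$ is additive along $\gamma$, (i) and \eqref{Reg} give
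\begin{equation}\label{Tri}
|u-y|+|u'-u|\leq|u'-y|+CR^{3/4}.
\end{equation}
The first claim follows by taking $u'=z$.

Put $a:=u-y$ and $b:=u'-y$. Squaring the inequality $|b-a|\leq|b|-|a|+CR^{3/4}$ gives
$$
|a||b|\,\Big|\frac a{|a|}-\frac b{|b|}\Big|^2\leq CR^{7/4}.
$$
So if $|a|,|b|\in[R/4,R]$, the directions of $a$ and $b$ differ by at most $CR^{-1/8}$.

We may assume that $\lambda:=|u-y|$ exceeds a large multiple of $D$, since otherwise the second claim is trivial. Let $u_0:=u$, and let $u_{k+1}$ be the first point after $u_k$ at distance $2^{k+1}\lambda$ from $y$. When there is no such point, put $u_{k+1}:=z$ and stop. In that case $2^{k-1}\lambda\leq|z-y|\leq2^{k+1}\lambda$ by \eqref{Tri}. Seen from $y$, the directions of $u_k$ and $u_{k+1}$ therefore differ by at most $C(2^k\lambda)^{-1/8}$ at every step. Summing over $k$ finishes the proof.
\end{proof}

\subsection{Regular crossings}
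Let $\gamma$ be the geodesic for $T_n$, oriented from $q(0)$ to $q(ne_1)$. Put
$$
\cT:=\{4^k:\ k\in\mathbb N,\ n^{1/2}\leq4^k\leq n/4\}.
$$
Let $y_s$ be the first point of $\gamma$ on the plane $\{x_1=s\}$.

\begin{proposition}\label{Pr33}
There are constants $D_1,C_1$ and an event $\cG$, with $\P(\cG)\to1$ as $n\to\infty$, on which the following hold.
\begin{enumerate}[(i)]
\item $|q(0)|\leq n^{1/8}$ and $|q(ne_1)-ne_1|\leq n^{1/8}$.
\item For each $t\in\cT$, the point $y_s$ is $D_1$-regular for at least $t/2$ integers $s\in(t,2t]$.
\item If $t\in\cT$, $s\in(t,2t]$ and $y=y_s$ is $D_1$-regular, then $|y-se_1|\leq C_1t^{7/8}$, and
\begin{equation}\label{Cone}
\big|u-y\mp|u-y|e_1\big|\leq C_1\big(1+|u-y|^{7/8}\big),\qquad u\in\gamma.
\end{equation}
Here the upper sign is for $u$ after $y$, and the lower sign for $u$ before $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a set of $D$-cubes connected if it is connected when touching cubes are taken as adjacent. Let $\theta_D:=C_2D^{-\kappa}$, with $C_2$ chosen below. Let $\cG$ be the event that (i) holds together with:
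\begin{enumerate}[(a)]
\item every $D$-cube with $D\geq n^{1/4}$ that meets $B(0,3n)$ is good;
\item for each dyadic $D\in[D_0,n^{1/4})$, every connected set of $k\geq n^{1/4}$ $D$-cubes that meets $B(0,2n^{1/8})$ contains at most $\theta_Dk$ bad cubes.
\end{enumerate}
Condition (i) holds with probability tending to one, and so does (a) by Lemma \ref{Le31}.

For (b), there are at most $Cn^{3/8}C^k$ connected sets of size $k$, and each has $2^k$ subsets. Among any $j$ cubes there are at least $cj$ for which the balls $B_\Delta(100)$ are disjoint. So (b) fails for a given $D$ with probability at most
$$
Cn^{3/8}\sum_{k\geq n^{1/4}}(2C)^k\exp(-cD^\kappa\theta_Dk).
$$
For $C_2$ large this is $O(n^{-1})$. Hence $\P(\cG)\to1$. We work on $\cG$ from now on.

By (a), $q(0)$ is $D$-regular for some $D\leq2n^{1/4}$. Lemma \ref{Le32} and (i) give
$$
\big|u-|u|e_1\big|\leq C\big(n^{1/4}+|u|^{7/8}\big),\qquad u\in\gamma.
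$$
Thus $|y_s-se_1|\leq Ct^{7/8}$ for $s\in(t,2t]$. Seen from $y_s$, the direction of $q(0)$ is within $Ct^{-1/8}$ of $-e_1$, and the direction of $q(ne_1)$ is within $Cn^{-1/8}$ of $e_1$. These endpoints are at distances at most $Ct$ and $Cn$, respectively. So \eqref{Cone} follows from Lemma \ref{Le32}(ii) applied at $y_s$, with a constant that depends on $D_1$.

It remains to prove (ii) for a suitable $D_1$. Take $D_1$ so large that $\theta_{D_1}\leq1/2$, and fix a dyadic $D\in[D_1,n^{1/4})$. Let $\gamma_t$ be the part of $\gamma$ up to the first vertex after $y_{2t}$. By \eqref{Reg} at $q(0)$, it costs at most $Ct$. Let $\Gamma$ be the set of $D$-cubes that meet $\gamma_t$. It is connected, and $k:=\#\Gamma\geq t/D\geq n^{1/4}$. We claim that
\begin{equation}\label{Ani}
k\leq Ct/D.
\end{equation}

By (b), $\Gamma$ contains at least $ck$ good cubes whose balls $B_\Delta(10)$ are disjoint. Spread the cost of each edge uniformly along that edge. For each of these cubes, $\gamma_t$ contains an arc in the closure of $B_\Delta(5)$ that joins $B_\Delta(1)$ to $\partial B_\Delta(5)$. There are two cases.
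\begin{itemize}
\item An edge longer than $D$ meets the arc. Then a piece of that edge of length $D$ lies in $B_\Delta(10)$, and it costs at least $D^\alpha\geq D$.
\item All edges that meet the arc have length at most $D$. Then they form a geodesic in $B_\Delta(10)$ whose ends are at distance at least $2D$. By \eqref{Euc} it costs at least $\mu D$.
\end{itemize}
So $\gamma_t$ costs at least $ckD$, and \eqref{Ani} follows.

A $D$-cube contains $y_s$ for at most $D$ integers $s$. By (b) and \eqref{Ani}, $y_s$ lies in a bad $D$-cube for at most $C\theta_Dt$ integers $s\in(t,2t]$. The sum of these numbers over dyadic $D\geq D_1$ is at most $t/2$ if $D_1$ is large. The scales $D\geq n^{1/4}$ are covered by (a). This proves (ii).
\end{proof}

\section{Proof of Theorem \ref{Main1}}

By rotation invariance we may take $x=ne_1$. Throughout this section we assume that
\begin{equation}\label{Ass}
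\P(T_n\in I)\geq1-\eta\quad\text{for an interval $I$ of length $\sigma\in[1,\log n]$.}
\end{equation}
It suffices to show that $\sigma\geq c(\log n)^{1/3}$ if $\eta$ is a small enough constant.

\subsection{Bending the environment}
The next lemma is the key step.

\begin{lemma}\label{Le41}
There are constants $A_0,C$ such that the following holds under \eqref{Ass}. For $A_1\geq A_0$, $t\in\cT$, $s\in(t,2t]$ and $e\in\{\pm e_2,\pm e_3\}$,
$$
\P\big(\cG,\ y_s\text{ is $D_1$-regular},\ y_s\cdot e\geq A_1\sqrt{\sigma t}\,\big)\leq2\eta+C/A_1.
$$
\end{lemma}

\begin{proof}
We treat $e=e_2$; the other cases are identical. Put
$$\eps:=\sqrt{\sigma/t},\qquad \phi:=\arctan\eps.$$
Note that $\eps\to0$ as $n\to\infty$, uniformly in $t\in\cT$.

(1) \emph{The bent environment.} Define two convex wedges
$$
N:=\{x_1<s-\eps|x_2|\},\qquad F:=\{x_1>s+\eps|x_2|\}.
$$
Let $\Psi$ be the rotation by $2\phi$ about the line $\{x_1=s,\ x_2=0\}$ for which
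\begin{equation}\label{Psi}
\Psi(s+\eps x_2,x_2,x_3)=(s-\eps x_2,x_2,x_3),\qquad x_2\geq0.
\end{equation}
In terms of the polar angle about this line,
$$
N=(\tfrac\pi2+\phi,\tfrac{3\pi}2-\phi),\quad F=(-\tfrac\pi2+\phi,\tfrac\pi2-\phi),\quad\Psi(F)=(-\tfrac\pi2+3\phi,\tfrac\pi2+\phi).
$$
So $N$ and $\Psi(F)$ are disjoint. Let $Q'$ be the Poisson process given by Lemma \ref{Le21}(i). Let $T'$ be the passage time in $Q'$ from $0$ to $\Psi(ne_1)$.

The variable $T'$ has the law of $T_{n'}$, where $n':=|\Psi(ne_1)|$. We have
$$
n^2-n'^2=2s(n-s)(1-\cos2\phi),\qquad\text{so}\qquad0\leq n-n'\leq4s\phi^2\leq8\sigma.
$$
By the triangle inequality and \eqref{Lin}, $\E|T_n-T_{n'}|\leq C\sigma$. Markov's inequality and \eqref{Ass} now give
\begin{equation}\label{Tail}
\P\big(T'<\inf I-\mu A_1\sigma/2\big)\leq\eta+C/A_1.
\end{equation}
We shall show that, on the event in the lemma,
\begin{equation}\label{Gain}
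T'\leq T_n-\mu A_1\sigma.
\end{equation}
For $A_1>2/\mu$, the lemma follows from \eqref{Ass}, \eqref{Tail} and \eqref{Gain}.

(2) \emph{Cutting the geodesic.} Work on the event in the lemma. Write $y:=y_s$ and $w:=\eps\,y\cdot e_2$. Then
$$A_1\leq A_1\sigma\leq w\leq C_1t^{7/8}.$$
We take $A_0$ large, so that $w$ exceeds $D_1$ and any other fixed constant needed below. Put $p^\pm:=y\pm we_1$. Then $p^-\in\partial N$, $p^+\in\partial F$, and $\Psi(p^+)=p^-$ by \eqref{Psi}.

Let $\varrho:=w+w^{9/10}$. By Lemma \ref{Le32}(i), the edges of $\gamma$ that meet $B(y,\varrho)$ have length at most $Cw^{3/4}$. In particular, the edge through $y$ lies in this ball. Both endpoints of $\gamma$ lie outside it. Let $a$ be the vertex just before the first vertex of $\gamma$ in $B(y,\varrho)$. Let $b$ be the vertex just after the last one. By \eqref{Cone},
\begin{equation}\label{ab}
|a-p^-|+|b-p^+|\leq Cw^{9/10}.
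\end{equation}

Let $u$ be a vertex of $\gamma$ up to and including $a$, and put $\lambda:=|u-y|\geq\varrho$. By \eqref{Cone},
$$
u_1+\eps|u_2|\leq s-\lambda+w+2C_1(1+\lambda^{7/8})<s,
$$
since $w$ is large and $9/10>7/8$. So all these vertices lie in $N$. In the same way, all vertices from $b$ onwards lie in $F$. By \eqref{Reg} and \eqref{ab}, the part of $\gamma$ between $a$ and $b$ costs
\begin{equation}\label{Cut}
T(a,b)\geq2\mu w-Cw^{9/10}.
\end{equation}

(3) \emph{Gluing.} Let $D\in[w,2w)$ be dyadic and $h:=h_D$. The $D$-cube containing $y$ is good. The segment from $a-3he_1$ to $p^--3he_1$ has its $h$-neighborhood inside $N$. Choose points on this segment with spacing at most one, and use (G1) to find a point of $Q$ within $h$ of each. This gives a path in $Q\cap N$ from $a$ to a point $a'\in B(p^-,4h)$. By \eqref{ab}, its cost is at most
$$Cw^{9/10}h^\alpha\leq Cw^{19/20}.$$
Likewise there is a path in $Q\cap F$, with the same bound on its cost, from a point $b'\in B(p^+,4h)$ to $b$. Since $\Psi(p^+)=p^-$, we have $|a'-\Psi(b')|\leq8h$.

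Now follow $\gamma$ from $q(0)$ to $a$, and go on to $a'$. Take the single edge from $a'$ to $\Psi(b')$. Then follow the image under $\Psi$ of the path from $b'$ to $b$ and of the rest of $\gamma$. All vertices of this path belong to $Q'$.

The closed balls of radius $n^{1/8}$ about $0$ and $ne_1$ lie in $N$ and $F$, respectively. By Proposition \ref{Pr33}(i), the ends of our path are therefore the points of $Q'$ nearest to $0$ and to $\Psi(ne_1)$. Using \eqref{Cut}, we get
$$
T'\leq T_n-T(a,b)+Cw^{19/20}\leq T_n-\mu w.
$$
This proves \eqref{Gain}.
\end{proof}

\subsection{End of the proof of Theorem \ref{Main1}}
We divide the argument into two steps.

(1) For $t\in\cT$ put $r_t:=A_1\sqrt{\sigma t}$. Call an integer $s\in(t,2t]$ \emph{useful} if $\cG$ occurs, $y_s$ is $D_1$-regular, and the last two coordinates of $y_s$ lie in $[-r_t,r_t]$. By Proposition \ref{Pr33}(ii) and Lemma \ref{Le41}, the expected number of useful $s$ is at least
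$$
\tfrac t2\P(\cG)-4t(2\eta+C/A_1).
$$
We fix $A_1$ so that this is at least $t/4$ whenever $\eta\leq1/100$ and $n$ is large.

Let $s$ be useful. By (G1), the arc of $\gamma$ from $y_s$ to its exit from $B(y_s,D_1)$ meets at most $D_1^4+1$ edges. One of them has length at least
$$\ell_0:=D_1/(D_1^4+1).$$
By Lemma \ref{Le32}(i), this edge lies in $B(y_s,C_3)$ for a constant $C_3$.

Since $\alpha>1$, we can fix $\zeta\in(0,1/2)$ with $2(1/2+\zeta)^\alpha<1$. Let $U_s$ be the ball of radius $\zeta\ell_0$ about the midpoint of the edge. Inserting any point of $U_s$ between the two ends of the edge lowers the cost of $\gamma$ by at least
$$
\big(1-2(1/2+\zeta)^\alpha\big)\ell_0^\alpha>0.
$$

(2) Choose greedily a set of useful integers in $(t,2t]$ at mutual distances larger than $4C_3$. It contains a fixed positive fraction of all useful integers. Let $\cC_t$ be the family of the corresponding balls $U_s$. These balls are disjoint, they belong to distinct edges, and they lie in
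$$
Z_t:=[t-2C_3,\,2t+2C_3]\times[-r_t-2C_3,\,r_t+2C_3]^2.
$$
The sets $Z_t$, $t\in\cT$, are disjoint, and $|Z_t|\leq C\sigma t^2$. We have $\#\cC_t\leq t$ and $\E\,\#\cC_t\geq ct$.

On $\cG$, adding points in $\bigcup_tZ_t$ does not change $q(0)$ or $q(ne_1)$. If the added points meet $j$ of the balls, we insert one point into each of the $j$ corresponding edges. So $T_n$ decreases by at least $cj$. Outside $\cG$ the families are empty.

Thus Proposition \ref{Pr22} applies to $\Phi=T_n$, with $A$ and $\delta$ depending only on $\alpha$, and with $m=\#\cT\geq c\log n$. For $\eta=\min(\eta_0,1/100)$ it gives $\sigma\geq c(\log n)^{1/3}$. The variance bound follows by taking $I$ centered at $\E T_n$. \qed

\section{Proof of Theorem \ref{Main2}}

Let $L(u,v)$ be the largest size of a chain of $Q$ in the open box with corners $u\leq v$. Put $\mathbf 1:=(1,1,1)$ and $L_n:=L(0,n\mathbf 1)$. By scaling the coordinates, the law of $L(u,v)$ depends only on the volume of the box.

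It is enough to prove the theorem for $L_n$ with $n=N^{1/3}$. Indeed, using one sequence of uniform points, we may write $L_n=H_{N'}$, where $N'$ is an independent Poisson variable of mean $N$. For $k\leq l$, a fixed longest chain among the first $l$ points is independent of their labels. Hence
$$\P(H_k\neq H_l)\leq\frac{l-k}{l}\,\E H_l\leq C(l-k)l^{-2/3}.$$
Since $|N'-N|\leq N^{3/5}$ with probability tending to one, $\P(L_n\neq H_N)\to0$.

\subsection{The longest chain}
Bollob\'as and Brightwell \cite{BB} proved concentration of $L_\ell$ and a rate of convergence for its mean, both on the scale $\ell^{1/2}$ up to logarithms. We use the following consequence: for every $k$,
\begin{equation}\label{BB}
\P\big(|L_\ell-\beta\ell|>\ell^{3/5}\big)=O(\ell^{-k}),\qquad\ell\to\infty.
\end{equation}
Fix, in a measurable way, a longest chain $q_1<\dots<q_{L_n}$ in $(0,n)^3$. Write $q_k^i$ for the $i$-th coordinate of $q_k$. In this section
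$$
\cT:=\{4^k:\ k\in\mathbb N,\ n^{4/5}\leq4^k\leq n/4\},\qquad J_t:=\Z\cap[1.3\beta t,\,1.7\beta t].
$$

\begin{lemma}\label{Le51}
There are $\delta\in(0,1/3)$ and an event $\cG$, with $\P(\cG)\to1$, on which $L_n\leq Cn$ and the following hold for all $t\in\cT$.
\begin{enumerate}[(i)]
\item At most $Ct$ points of the chain have a coordinate smaller than $2t$.
\item For $k\in J_t$, both $q_k$ and $q_{k+1}$ lie in $[1.2t,1.8t]^3$.
\item At least $\beta t/7$ indices $k\in J_t$ are \emph{fat}, meaning that all coordinates of $q_{k+1}-q_k$ are at least $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf g(x)$ and $\mathsf a(x)$ be the geometric and arithmetic means of the coordinates of $x$. Apply \eqref{BB} to all boxes with corners in a grid of mesh at most $1/n$ and volume at least $n^{3/2}$. Use stochastic monotonicity in the volume for the smaller grid boxes, and monotonicity under inclusion for general boxes. With probability tending to one,
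$$
|L(u,v)-\beta\,\mathsf g(v-u)|\leq Cn^{3/5},\qquad0\leq u\leq v\leq n\mathbf 1.
$$
We work on this event. We have $L(0,q_k)=k-1$ and $L(q_k,n\mathbf 1)=L_n-k$. Hence
$$
\mathsf g(q_k)+\mathsf g(n\mathbf 1-q_k)\geq n-Cn^{3/5}=\mathsf a(q_k)+\mathsf a(n\mathbf 1-q_k)-Cn^{3/5}.
$$
Since $\mathsf g\leq\mathsf a$, this gives $\mathsf a(q_k)-\mathsf g(q_k)\leq Cn^{3/5}$. Moreover,
$$\mathsf a(x)-\mathsf g(x)\geq c\max_{i,j}|x_i-x_j|^2/\mathsf a(x).$$
Indeed, both sides are homogeneous of degree one, and on the simplex $\{\mathsf a=1\}$ the left side vanishes only at $\mathbf 1$, where its Hessian is positive definite. Therefore
$$
\mathsf a(q_k)=k/\beta+O(n^{3/5}),\qquad\max_{i,j}|q_k^i-q_k^j|\leq C\big(n^{3/5}\mathsf a(q_k)\big)^{1/2}.
$$
As $t\geq n^{4/5}$, (i) and (ii) follow.

For (iii), let $j:=\#J_t\geq0.3\beta t$. Consider chains of $j+1$ points in $[0,2t]^3$ in which at least $j/2$ increments have a coordinate smaller than $\delta$. The coordinates of all increments add up to at most $6t$. Insert the factor $\exp(6t-\text{this sum})\geq1$, and integrate over the first point and the increments. The expected number of such chains is at most
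$$
(2t)^3e^{6t}\,2^j(3\delta)^{j/2}.
$$
For $\delta$ small this is at most $e^{-t}$. Together with (ii), this proves (iii).
\end{proof}

For a fat index $k$, put $U_k:=q_k+(0,\delta)^3$. These cubes are disjoint. If we add one point in each of any $j$ of them, the chain becomes longer by $j$.

\subsection{Bending the chain}
Assume from now on that
\begin{equation}\label{Ass2}
\P(L_n\in I)\geq1-\eta\quad\text{for an interval $I$ of length $\sigma\in[1,\log n]$.}
\end{equation}
For $t\in\cT$, $s\in[t,2t]$ and $i\neq j$, let $M_s^{ij}$ be the number of fat $k\in J_t$ with $U_k\subset\{x_j<s<x_i\}$.

\begin{lemma}\label{Le52}
There is a constant $A_1$ such that, under \eqref{Ass2},
$$\P\big(\cG,\ M_s^{ij}\geq A_1\sqrt{\sigma t}\,\big)\leq4\eta.$$
\end{lemma}

\begin{proof}
Put $\eps:=\sqrt{\sigma/t}$. Let $h:=-1$ on $[0,s)$ and $h:=s/(n-s)$ on $[s,n]$, so that $\int_0^nh=0$. Define
$$
f(x):=\big(1+\eps h(x_i)\big)\big(1-\eps h(x_j)\big).
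$$
Delete each point $x$ of $Q\cap[0,n]^3$ independently with probability $(1-f(x))_+$. Then add an independent Poisson process of intensity $(f-1)_+$. The result is a Poisson process of intensity $f$. By Lemma \ref{Le21}(ii), the size $L'$ of its longest chain has the law of $L_n$. So
\begin{equation}\label{LL}
\P(L'-L_n>\sigma)\leq2\eta.
\end{equation}

Condition on a configuration $Q$ in the event of the lemma. We examine the four regions on which $f$ is constant.
\begin{itemize}
\item The chain has no point in $\{x_i<s\leq x_j\}$. Such a point would not be comparable with the points of the cubes counted by $M_s^{ij}$.
\item On $\{x_i,x_j<s\}$ we have $f=1-\eps^2$, and the chain has at most $Ct$ points there.
\item On $\{x_i,x_j\geq s\}$ we have $f\geq1-C\eps^2t^2/n^2$, and the chain has at most $Cn$ points there.
\item On $\{x_j<s\leq x_i\}$ we have $f\geq1+\eps$.
\end{itemize}
So the expected number of points deleted from the chain is at most $C\eps^2t=C\sigma$. Each of the $M_s^{ij}$ cubes receives a new point with probability at least $\eps\delta^3/2$, independently of the others. The expected number of cubes that receive a point is thus at least $A_1\delta^3\sigma/2$.

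The surviving points of the chain, together with one new point from each such cube, form a chain. If $A_1$ is large, Markov's and Chebyshev's inequalities give $L'-L_n>\sigma$ with conditional probability at least $1/2$. The lemma now follows from \eqref{LL}.
\end{proof}

We can now give:

\begin{proof}[Proof of Theorem \ref{Main2}]
Put $r_t:=A_2\sqrt{\sigma t}$, where $A_2\geq1$ is a constant to be chosen. Note that $r_t=o(t)$. On $\cG$, let $W^{ij}$ be the number of fat $k\in J_t$ with $q_k^i-q_k^j>2r_t$. Outside $\cG$, put $W^{ij}:=0$.

Such an index $k$ is counted by $M_s^{ij}$ for every $s\in(q_k^i-r_t,\,q_k^i)$, and this interval lies in $[t,2t]$. For a given $s$, at most $2r_t/\delta$ fat indices have $q_k^i\in(s,s+r_t)$, because these coordinates are $\delta$-separated. Therefore
$$
r_tW^{ij}\leq1_{\cG}\int_t^{2t}\min\big(M_s^{ij},\,2r_t/\delta\big)\,ds.
$$
By Lemma \ref{Le52},
$$
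\E W^{ij}\leq\big(A_1/A_2+8\eta/\delta\big)\,t.
$$

On $\cG$, let $\cC_t$ consist of the cubes $U_k$ for which $k\in J_t$ is fat and $\max_{i,j}|q_k^i-q_k^j|\leq2r_t$. Outside $\cG$, let $\cC_t$ be empty. There are six ordered pairs $(i,j)$. By Lemma \ref{Le51}(iii), we can fix $A_2$ large and $\eta_1$ small so that
$$\E\,\#\cC_t\geq\beta t/10\qquad\text{whenever }\eta\leq\eta_1.$$
Also $\#\cC_t\leq\beta t$. The cubes of $\cC_t$ lie in
$$
Z_t:=\big\{x\in[t,2t]^3:\ \max_{i,j}|x_i-x_j|\leq2r_t+1\big\}.
$$
These sets are disjoint, and $|Z_t|\leq C\sigma t^2$.

Thus Proposition \ref{Pr22} applies to $\Phi=L_n$, with $m=\#\cT\geq c\log n$. For $\eta=\min(\eta_0,\eta_1)$ it shows that \eqref{Ass2} forces $\sigma\geq c(\log n)^{1/3}$. This completes the proof.
\end{proof}

\end{document}
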